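\documentclass[10pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}
\newtheorem*{sthm}{Theorem}
\newtheorem*{claim}{Claim}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem*{rem}{Remark}
\newcommand{\Col}{\mathrm{Col}}
\newcommand{\CC}{\mathrm{CC}}
\newcommand{\age}{\mathrm{age}}
\newcommand{\ot}{\mathrm{ot}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fC}{\mathfrak{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\begin{document}
\title[\null]{Chang's Conjectures at every infinite cardinal}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Starting from less than an almost huge cardinal, we build a model of GCH in which
Chang's Conjecture for consecutive tuples of any finite length holds at every
infinite cardinal, regular or singular.
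\end{abstract}

\maketitle

\section{Introduction}
Chang's Conjecture (CC) is a L\"owenheim--Skolem property in which several
cardinalities are prescribed at once.
For infinite cardinals $\nu_0>\dots>\nu_n$ and $\mu_0>\dots>\mu_n$, the notation
$(\nu_0,\dots,\nu_n)\twoheadrightarrow(\mu_0,\dots,\mu_n)$ stands for:
\begin{quote}
If a structure of size $\nu_0$ in a countable language has distinguished subsets of
sizes $\nu_1,\dots,\nu_n$, then some elementary substructure of size $\mu_0$ meets
them in sets of sizes $\mu_1,\dots,\mu_n$.
\end{quote}
We are concerned with the instances in which the two sides overlap most:
\begin{equation}\tag{$*$}
(\mu^{+n+1},\dots,\mu^{+2},\mu^{+})\twoheadrightarrow(\mu^{+n},\dots,\mu^{+},\mu).
\end{equation}

For $n=1$ and regular $\mu$, a model of $(*)$ is obtained from a huge cardinal by the
method of Kunen~\cite{ku}.
Foreman~\cite{f} settled the case $n=2$, $\mu=\omega$ using a 2-huge cardinal.
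A simpler forcing for $n=2$ was found in \cite{es}:

\begin{sthm}[Eskew--Shioya]
If $\kappa$ is 2-huge and $\mu<\kappa$ is regular, then some poset forces
$\kappa=\mu^+$ and
$(\mu^{+3},\mu^{+2},\mu^+)\twoheadrightarrow(\mu^{+2},\mu^+,\mu)$.
\end{sthm}

The case $n=3$ is left open in \cite{es}, the obstacle being Foreman's
``ghost coordinates'' (see \cite{ff}).
That paper also proposes to get many instances for triples below $\omega_\omega$ in
one model.
For pairs a global result is known \cite{eh}:

\begin{sthm}[Eskew--Hayut]
Relative to a huge cardinal, it is consistent that
$(\nu^+,\nu)\twoheadrightarrow(\mu^+,\mu)$ for all successor cardinals $\nu$ and all
infinite $\mu<\nu$.
\end{sthm}

Here we obtain all instances of $(*)$ together:

\begin{thm}\label{main}
Assume GCH.
Suppose $\kappa$ is a Vop\v{e}nka cardinal which is $\kappa^+$-supercompact.
Then in some generic extension $W$, $\kappa$ is inaccessible and every infinite
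cardinal $\mu<\kappa$ satisfies $2^\mu=\mu^+$ and
$$(\mu^{+n+1},\dots,\mu^{+2},\mu^{+})\twoheadrightarrow(\mu^{+n},\dots,\mu^{+},\mu)
\quad\text{for all }n<\omega.$$
\end{thm}

Thus $(*)$ holds in the ZFC model $V_\kappa^W$ for every $n$ and every infinite $\mu$,
singular cardinals included.
The hypothesis has lower consistency strength than those of the two theorems above.
Indeed, if $j$ witnesses that $\kappa$ is almost huge, then $\kappa$ is Vop\v{e}nka and
supercompact in $V_{j(\kappa)}$ (see \cite[\S24]{ka}), and both properties survive the
usual forcing of GCH \cite{b,m}.

Theorem~\ref{main} decides CC for all tuples of cardinals at finite distance from one
another:

\begin{cor}\label{all}
The following holds in $V_\kappa^W$.
Let $\mu$ be an infinite cardinal, and let $a_0>\dots>a_n$ and $b_0>\dots>b_n$ be
natural numbers. Then
$$(\mu^{+a_0},\dots,\mu^{+a_n})\twoheadrightarrow(\mu^{+b_0},\dots,\mu^{+b_n})
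\quad\text{iff}\quad a_0-b_0\ge\dots\ge a_n-b_n\ge0.$$
\end{cor}

The inequalities are necessary in ZFC, so no model satisfies more of these instances.

For a single instance of $(*)$ our forcing is a small preparation followed by a finite
iteration of ordinary collapses.
The embedding that we lift is defined on an initial segment of a finite
\emph{iterate} of $V$.
Generic filters over the iterate are built with the help of $\diamondsuit$.
So the forcing needs no extra coordinates to supply them, and ghost coordinates do not
arise.
Each additional cardinal in $(*)$ costs one more ultrapower (\S\S4--5).
The instances are then put together in an inner model of a Radin extension
(\S\S6--7).

Several ingredients come from earlier work.
Hayut~\cite{ha} and Eskew--Hayut~\cite{eh} derived non-overlapping instances of CC
at the successors of a partially supercompact cardinal, and Radin forcing was used
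for a global CC in \cite{eh}.
Our preparation is Hamkins' lottery version \cite{h} of Laver's \cite{l}.
A Laver-style preparation is also combined with collapses by Fernandes~\cite{fe}, to
make every singular cardinal J\'onsson.
The idea of meeting $\lambda^+$ requirements by means of $\diamondsuit_\lambda$ is
Shelah's \cite{s}.
We pass from products to iterations by term forcing, as in \cite{es}.

\section{Preliminaries}
Background on large cardinals is in \cite{ka}, and on lifting embeddings in \cite{c}.
A poset is $\nu$-closed if descending sequences of length $<\nu$ have lower bounds.
We take $\Col(\nu,\theta)$ to be ${}^{<\nu}\theta$, ordered by extension.
An elementary embedding $e:M\to N$ has \emph{width} $<\lambda$ if each element of $N$
is $e(f)(a)$ for some $a$ and some function $f\in M$ whose domain is an ordinal
$<\lambda$. This property is inherited by lifts of $e$.
We use the following standard facts (see \cite{c}, and \cite[\S2]{ed} for (A) without
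separativity).
\begin{itemize}
\item[(A)] Let $\nu>\omega$ be regular, $\theta>\nu$ inaccessible and $Q$ a
$\nu$-closed poset of size $\le\theta$.
Then $Q\times\Col(\nu,\theta)$ is forcing equivalent to $\Col(\nu,\theta)$.
\item[(B)] Let $e:M\to N$ have width $<\lambda$, and let $H$ be $M$-generic for a
poset $Q$ adding no sequences of ordinals of length $<\lambda$.
Then $e[H]$ generates an $N$-generic filter on $e(Q)$.
\item[(C)] Let $N$ be an inner model of $M$ closed under $\gamma$-sequences, and let
$G$ be $M$-generic for a poset in $N$ of size $\le\gamma$.
Then $N[G]$ is closed under $\gamma$-sequences in $M[G]$.
\end{itemize}

Let $\CC(\mu,n)$ assert that for every $F:(\mu^{+n+1})^{<\omega}\to\mu^{+n+1}$ there is
a set $x$ closed under $F$ with $\mu\subset x\subset\mu^{+n+1}$ and
$|x\cap\mu^{+l+1}|=\mu^{+l}$ for all $l\le n$.
We call $x$ a witness for $F$.
As $\mu\subset x$, we can treat $\mu$ many functions at once.
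In particular $\CC(\mu,n)$ implies $(*)$.

\begin{lem}\label{basic}
Assume $\CC(\mu,n)$.
\begin{enumerate}
\item $\CC(\mu,m)$ and $\CC(\mu^+,m)$ hold for all $m<n$.
\item Every $F$ in a $\mu^+$-cc extension has a witness in the ground model.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Truncating witnesses gives $\CC(\mu,m)$, so it is enough to show $\CC(\mu^+,n-1)$.
Given $F$, write $\mathrm{cl}$ for closure under $F$.
For $1\le l\le n$ put
$F_l(s)=\sup(\mathrm{cl}(\mu^+\cup\mathrm{ran}\,s)\cap\mu^{+l+1})<\mu^{+l+1}$.
Take a common witness $x$ for the $F_l$.
Then $\mathrm{cl}(x\cup\mu^+)\cap\mu^{+l+1}$ is bounded by $\sup(x\cap\mu^{+l+1})$, and
so has size $\mu^{+l}$.

(2) A name $\dot F(s)$ has at most $\mu$ possible values.
Take a witness for $\mu$ many functions that list them.
\end{proof}

The next lemma is our source of generic filters.

\begin{lem}\label{diamond}
Let $i:V\to M\subset V$ be elementary with critical point $\eta$, and let
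$\lambda>\eta$ be regular. Assume
\begin{enumerate}
\item $|\beta|^{<\eta}<\lambda$ for all $\beta<\lambda$, and $\diamondsuit(S)$ holds for
$S=\{\beta<\lambda:\mathrm{cf}\,\beta\ge\eta\}$,
\item $i$ has width $<\lambda$ and $|i(\lambda)|=\lambda$, and
\item $M$ is closed under sequences of length $<\lambda$.
\end{enumerate}
If $\nu$ is regular in $M$ and $\lambda\le\nu<i(\eta)$, then $V$ contains an
$M$-generic filter on $\Col(\nu,i(\lambda))^M$.
\end{lem}

\begin{proof}
Put $Q_\beta={}^{<\eta}\beta$ and $P=\Col(\nu,i(\lambda))^M$, so that
$P\subset i(Q_\lambda)$.
The sets $Q_\beta$ with $\beta<\lambda$ have size $<\lambda$, and their sequence is
continuous at points of $S$.
So by $\diamondsuit(S)$ and $|i(\lambda)|=\lambda$ there is
$\langle(F_\beta,a_\beta):\beta\in S\rangle$ with the following property.
Whenever $\iota<\lambda$, $F:\iota\times Q_\lambda\to Q_\lambda$ and $a<i(\iota)$,
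stationarily many $\beta\in S$ satisfy $F_\beta=F|(\iota\times Q_\beta)$ and
$a_\beta=a$.

Define a descending sequence $\langle p_\beta:\beta<\lambda\rangle$ in $P$, starting
with $\emptyset$.
At limit stages take unions, which are conditions by (3).
Let $p_{\beta+1}=i(F_\beta)(a_\beta,p_\beta)$ if this is defined and is a condition
extending $p_\beta$. Otherwise let $p_{\beta+1}=p_\beta$.

Let $D\in M$ be dense in $P$.
Choose $d:i(Q_\lambda)\to i(Q_\lambda)$ in $M$ which maps each $p\in P$ to an extension
in $D$.
By (2) we have $d=i(F)(a,\cdot)$ for some $F$ and $a$ as above.
Also by (2), $i[\lambda]$ is cofinal in $i(\lambda)$.
As every condition has bounded range, $p_\beta\in i(Q_\beta)$ for club many $\beta$.
Take such a $\beta$ at which $F$ and $a$ are guessed.
Then $p_{\beta+1}=d(p_\beta)\in D$.
\end{proof}

Condition (1) is well known to hold when $\lambda$ is measurable.
By Gregory~\cite{gr} it also holds when $\lambda=\chi^+=2^\chi$ and $\chi^\eta=\chi$.

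For inaccessible cardinals $\theta_0<\dots<\theta_m$ let
$$P(\theta_0,\dots,\theta_m)=\Col(\theta_0^+,\theta_1)*\dot{\Col}(\theta_1^+,\theta_2)*
\dots*\dot{\Col}(\theta_{m-1}^+,\theta_m),$$
which is trivial if $m=0$.
This poset is $\theta_0^+$-directed closed and has size $\le\theta_m$.
It turns $\theta_l^+$ into $\theta_0^{+l+1}$ for $l\le m$.
Each iterand is weakly homogeneous and definable from ordinals.
Hence the trivial condition decides all statements with parameters from the ground
model.

\section{The preparation}
This section provides a small poset $\mathbb L$ and a set $A$ of cardinals to be
collapsed.
From now on we assume the hypothesis of Theorem~\ref{main}.
Fix a $\kappa^+$-supercompactness embedding $j^*$ with critical point $\kappa$, and let
$U$ be the normal measure derived from it.

Let $T\subset V_\kappa$ and $\eta<\gamma<\kappa$.
A \emph{$(T,\eta,\gamma)$-measure} is an $\eta$-complete normal fine ultrafilter on
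$\mathcal P_\eta(V_\gamma)$ whose embedding $j$ satisfies
$j(T)\cap V_\gamma=T\cap V_\gamma$.
Call $\eta$ \emph{$T$-supercompact} if such a measure exists for all
$\gamma\in(\eta,\kappa)$.
Since $\kappa$ is Vop\v{e}nka, for each $T$ there are unboundedly many
$T$-supercompact $\eta<\kappa$ (see \cite[24.19]{ka} and \cite[\S5]{p}).
The following is an argument of Menas \cite{m} with a predicate added.

\begin{lem}\label{menas}
Suppose $\eta$ is $T$-supercompact.
Then there is $f:\eta\to\eta$ such that for each regular $\gamma\in(\eta,\kappa)$ the
embedding $j$ of some $(T,\eta,\gamma)$-measure satisfies $j(f)(\eta)=\gamma$.
\end{lem}

\begin{proof}
Let $f(\alpha)$ be the least $\gamma\in(\alpha,\eta)$ with no
$(T,\alpha,\gamma)$-measure, or $0$ if there is no such $\gamma$.
Given a regular $\gamma\in(\eta,\kappa)$, take a $(T,\eta,\gamma)$-measure whose
embedding $j:V\to M$ has the least value of $j(\eta)$.
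Since $M$ is closed under $|V_\gamma|$-sequences, for $\gamma'\le\gamma$ the
$(j(T),\eta,\gamma')$-measures of $M$ are the $(T,\eta,\gamma')$-measures that lie in
$M$.
For $\gamma'<\gamma$ there is one, because $V_\gamma\subset M$.
Suppose there were one for $\gamma'=\gamma$, with embedding $j'$.
Then $M$ would compute $j'(\eta)$ correctly.
As $j(\eta)>\gamma$ is inaccessible in $M$, we would get $j'(\eta)<j(\eta)$.
\end{proof}

For a structure $\fC$ let $\age(\fC)$ be the class of pairs $(\fB,p)$ such that $\fB$ is
a structure and $p$ is a partial function that extends to an elementary embedding of
$\fB$ into $\fC$.

By recursion on $r<\omega$ we choose the following objects.
Here $\theta$ ranges over the inaccessible cardinals $<\kappa$ above the $\eta$'s
chosen so far. We begin with $\fA_0(\theta)=(H_{\theta^{++}},\in)$.
\begin{itemize}
\item $T_r$ is the set of $t\in V_\kappa$ with
$\{\theta:t\in\age(\fA_r(\theta))\}\in U$.
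\item $\eta_r$ is a $T_r$-supercompact cardinal above the earlier ones, and $f_r$ is
given for it by Lemma~\ref{menas}.
\item $j_{r\theta}$ is the embedding of a $(T_r,\eta_r,\theta^{+3})$-measure, with
$j_{r\theta}(f_r)(\eta_r)=\theta^{+3}$.
\item $D_r(\theta)=\{X\subset\mathcal P_{\eta_r}(\theta):
j_{r\theta}[\theta]\in j_{r\theta}(X)\}$.
\item $\fA_{r+1}(\theta)=(H_{\theta^{++}},\in,D_r(\theta))$, with $D_r(\theta)$ as a
constant.
\end{itemize}
The normal fine measure $D_r(\theta)$ concentrates on the sets $x$ with
$f_r(x\cap\eta_r)\ge\ot\,x$.

Let $\mathbb L$ be the following Easton support iteration of length $\sup_r\eta_r$.
Given a stage $\alpha$, let $r$ be least with $\alpha<\eta_r$.
If $\alpha$ is inaccessible and closed under $f_r$, we force with the lottery sum of all
$\alpha$-directed closed posets whose underlying set is an ordinal $\le f_r(\alpha)$.
That is, the generic filter selects one of these posets and is generic for it.
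All other stages are trivial.
For $\eta=\eta_r$ we have $\mathbb L\simeq\mathbb L_\eta*\dot{\mathbb L}^\eta$, where
$\mathbb L_\eta\subset V_\eta$ is $\eta$-cc and $\dot{\mathbb L}^\eta$ is forced to be
$\eta$-directed closed.

Next put $T_\omega=\bigcup_{r<\omega}\{r\}\times T_r$.
Choose a $T_\omega$-supercompact $\eta_\omega$ with $\mathbb L\in V_{\eta_\omega}$, and
choose $f_\omega$ and $j_{\omega\theta}$ as before.
Let $A$ be the set of measurable $\theta\in(\eta_\omega,\kappa)$ such that
$$\age(\fA_r(\theta))\cap V_\theta=T_r\cap V_\theta\quad\text{for all }r<\omega.$$
Then $A\in U$, since $U$ is normal and concentrates on measurable cardinals.

\begin{lem}\label{realize}
Let $r<\omega$ and $s\in\{r,\omega\}$, and let $\theta<\theta'$ be in $A$.
If $\age(\fC)\cap V_{\eta_s}\subset T_r$, then
$\age(j_{s\theta}(\fC))\cap V_{\theta^{+3}}\subset\age(\fA_r(\theta'))$.
\end{lem}

\begin{proof}
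Write $j:V\to M$ for $j_{s\theta}$, and let $t\in\age(j(\fC))\cap V_{\theta^{+3}}$.
By closure, $M$ contains an embedding witnessing this.
Since $j(\eta_s)>\theta^{+3}$, elementarity gives $t\in j(T_r)$.
Hence $t\in T_r\cap V_{\theta'}\subset\age(\fA_r(\theta'))$.
\end{proof}

\section{Iterated ultrapowers}
In this section and the next we fix $n<\omega$ and
$\mu=\theta_0<\dots<\theta_{n+1}$ from $A$.
We first construct in $V$ the embeddings that are to be lifted.

\begin{prop}\label{ground}
For $m\le n$ there are inner models $N_m$ and elementary embeddings
$$e_m:V\to N_m\quad\text{and}\quad
k_m:e_m(\fA_{n-m}(\theta_m))\to\fA_{n-m}(\theta_{m+1})$$
with the following properties, where $\bar\theta_0=\mu$ and
$\bar\theta_{m+1}=e_m(\theta_m)$.
\begin{enumerate}
\item $e_m$ has width $<\theta_m$ and critical point $\ge\eta_{n-m}$, and
$|\bar\theta_{m+1}|=\theta_m$.
\item $e_0$ has critical point $\eta_\omega$, and $e_0(\eta_\omega)>\mu$.
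The model $N_0$ is closed under sequences of length $<\mu$, and $k_0$ is the identity
on $\mu+1$.
\item For $m<n$ we have $e_{m+1}=i_m\circ e_m$, where $i_m:N_m\to N_{m+1}$ is the
ultrapower of $N_m$ by $e_m(D_{n-m-1}(\theta_m))$.
\item For $m<n$, $k_{m+1}$ and $k_m$ agree on $(H_{\bar\theta_{m+1}^+})^{N_m}$.
\end{enumerate}
\end{prop}

By (1), $e_m$ is continuous at regular cardinals $\ge\theta_m$, and
$|e_m(\beta)|\le|\beta|^{<\theta_m}\cdot\theta_m$ for all $\beta$.
So by GCH it fixes $\theta_m^+$, $\theta_m^{++}$ and all inaccessible cardinals
$>\theta_m$.
In particular the domain of $k_m$ lies in $V_{\theta_m^{+3}}$.
Also $k_m(\bar\theta_{m+1})=\theta_{m+1}$, as $\theta$ is definable in
$H_{\theta^{++}}$.
By (3), $N_{m+1}$ is closed under $\bar\theta_{m+1}$-sequences in $N_m$, so (4) makes
sense.

\begin{proof}
Write $j:V\to M$ for $j_{\omega\mu}$ and let
$$X=\{j(f)(j[\beta]):\eta_\omega\le\beta<\mu,\
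f:\mathcal P_{\eta_\omega}(\beta)\to V\}.$$
This is an increasing union of elementary substructures of $M$ containing
$\mathrm{ran}\,j$.
Let $\sigma:N_0\to X$ be the inverse of the transitive collapse, and let
$e_0=\sigma^{-1}\circ j$.
We have $\mu\subset X$ since $\beta=\ot\,j[\beta]$, and $\mu\in X$ since
$\mu^{+3}=j(f_\omega)(\eta_\omega)$.
So $\sigma$ is the identity on $\mu+1$.
A sequence in $X$ of length $\zeta<\mu$ can be written as
$\langle j(f_\xi)(j[\beta]):\xi<\zeta\rangle$ with a single $\beta\ge\zeta$.
It equals $j(f)(j[\beta])$, where $f(x)$ lists the values $f_\xi(x)$ for
$\xi\in x\cap\zeta$ in the order of their indices.
Thus $e_0$ and $N_0$ satisfy (1) and (2).
The map $\sigma$ shows that
$(e_0(\fA_n(\mu)),\mathrm{id}|(\mu+1))\in\age(j(\fA_n(\mu)))$.
So Lemma~\ref{realize} provides $k_0$.

Now suppose $m<n$ and $e_m$, $k_m$ are given. Put
$$r=n-m-1,\quad\eta=\eta_r,\quad\theta=\theta_{m+1},\quad
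\bar\theta=\bar\theta_{m+1},\quad\bar D=e_m(D_r(\theta_m)).$$
Both $e_m$ and $k_m$ are the identity below $\eta_{r+1}$.
So in $N_m$, $\bar D$ is a normal fine measure on $\mathcal P_\eta(\bar\theta)$.
Since $k_m$ preserves the constant, $k_m(\bar D)=D_r(\theta)$.
Define $i_m$ and $e_{m+1}$ by (3).
Then $e_{m+1}$ has width $<\theta$ and critical point $\eta$, and it fixes $\theta$.
This gives (1).

To find $k_{m+1}$, consider
$\pi=k_m\circ e_m:H_{\theta_m^{++}}\to H_{\theta^{++}}$.
Let $\pi^*:V\to M^*$ be the ultrapower by the extender derived from $\pi$ with
generators in $V_\theta$, so that
$$M^*=\{\pi^*(f)(b):f:V_{\theta_m}\to V,\ b\in V_\theta\}.$$
Given $(f_\xi,b_\xi)$ for $\xi<\eta$, put $b=\langle b_\xi:\xi<\eta\rangle\in V_\theta$
and $f(x)=\langle f_\xi(x(\xi)):\xi<\eta\rangle$.
As $\pi$ is the identity on $\eta+1$, $\pi^*(f)(b)$ is the sequence of the
$\pi^*(f_\xi)(b_\xi)$.
Hence $M^*$ is well-founded and closed under $\eta$-sequences.
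As usual, $V_\theta\subset M^*$ and $\pi^*$ agrees with $\pi$ on subsets of
$V_{\theta_m}$.

By (1) we can define $k^*:N_m\to M^*$ by
$$k^*(e_m(f)(a))=\pi^*(f)(k_m(a))\qquad
(f:V_{\theta_m}\to V,\ a\in e_m(V_{\theta_m})).$$
This is well defined and elementary, because $a\in e_m(Z)$ iff $k_m(a)\in\pi^*(Z)$ for
all $Z\subset V_{\theta_m}$.
Each subset of $e_m(V_{\theta_m})$ in $N_m$ is a section of $e_m(Z)$ for some
$Z\subset V_{\theta_m}\times V_{\theta_m}$.
So $k^*$ and $k_m$ agree on these subsets.

Now let $j=j_{r\theta}$, and define $\tau:N_{m+1}\to j(M^*)$ by
$$\tau([g]_{\bar D})=j(k^*(g))(j[\theta]).$$
For $Y\subset\mathcal P_\eta(\bar\theta)$ in $N_m$ we have
$$Y\in\bar D\iff k^*(Y)\in D_r(\theta)\iff j[\theta]\in j(k^*(Y)).$$
So $\tau$ is well defined and elementary, and $\tau\circ e_{m+1}=j\circ\pi^*$.
A set $B\subset\bar\theta$ in $N_m$ is represented by
$x\mapsto\{\ot(x\cap\xi):\xi\in x\cap B\}$.
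It follows that $\tau(B)=k^*(B)=k_m(B)$.
Since such sets code all elements of $(H_{\bar\theta^+})^{N_m}$, the map $\tau$ extends
$p=k_m|(H_{\bar\theta^+})^{N_m}$.

Let $\fB=e_{m+1}(\fA_r(\theta))$ and $\fC=\pi^*(\fA_r(\theta))$.
Then $\tau$ shows that $(\fB,p)\in\age(j(\fC))\cap V_{\theta^{+3}}$.
Since $\theta\in A$ and $\pi^*$ fixes $T_r\cap V_\eta$, the model $M^*$ satisfies
$\age(\fC)\cap V_\eta=T_r\cap V_\eta$.
By the closure of $M^*$, this holds in $V$ as well.
So by Lemma~\ref{realize}, $p$ extends to an elementary
$k_{m+1}:\fB\to\fA_r(\theta_{m+2})$.
\end{proof}

Put $\nu_0=(\mu^+)^{N_0}$ and $\nu_{m+1}=\theta_m^+$ for $m\le n$.
Then $|\nu_0|=\mu$.
For $l\le m+1$, $\nu_l$ is the successor of $\bar\theta_l$ in $N_m$, and
$$k_m(\bar\theta_l)=\theta_l,\qquad k_m(\nu_l)=\theta_l^+.$$
Moreover $V_\mu\subset N_m$, and $k_m$ is the identity on $V_\mu$.

\section{Master conditions}
Let $L\subset\mathbb L$ be $V$-generic. This section is devoted to

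\begin{prop}\label{local}
In $V[L]$, $P(\theta_0,\dots,\theta_{n+1})$ forces $\CC(\theta_0,n+1)$.
\end{prop}

\begin{proof}
By homogeneity it is enough to produce one generic extension in which $\CC(\mu,n+1)$
holds. Each $k_m$ lifts trivially through $L$.
Let $P_m=P(\theta_0,\dots,\theta_m)^{V[L]}$.
Let $\bar P_0$ be trivial and
$\bar P_{m+1}=P(\bar\theta_0,\dots,\bar\theta_{m+1})^{N_m[L]}$.
For $m<n$ the model $N_{m+1}[L]$ computes the same poset $\bar P_{m+1}$.

By recursion on $m\le n$ we choose a $V[L]$-generic $G_m\subset P_m$ and filters
$g_m,J_m,h_m\in V[L][G_m]$ as follows.
\begin{itemize}
\item[(a)] $g_m\subset\bar P_m$ is $N_m[L]$-generic, and $k_m[g_m]\subset G_m$.
\item[(b)] $J_m$ is generic over $N_m[L][g_m]$ for a poset which is $\nu_m$-closed and
of size $\le\bar\theta_{m+1}$ there. In $V[L][G_m]$ the embedding $e_m$ lifts to
$$e_m:V[L][G_m]\to S_m=N_m[L][g_m][J_m].$$
\item[(c)] $h_m\subset\Col(\nu_m,\bar\theta_{m+1})^{S_m}$ is $S_m$-generic.
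\end{itemize}

The filters $G_0$, $g_0$ and $J_0$ are trivial, and $e_0$ lifts because
$\mathbb L\in V_{\eta_\omega}$.
In $V[L]$ the cardinal $\mu$ is measurable, and $\mu<\nu_0<e_0(\eta_\omega)$.
So Lemma~\ref{diamond} with $\lambda=\mu$ yields $h_0$.

Suppose (a)--(c) hold for $m$.
Write $\bar\theta=\bar\theta_{m+1}$ and $\lambda=\nu_{m+1}=\theta_m^+$.
Step~1 below is carried out for $m\le n$, and Steps~2 and 3 for $m<n$.

\smallskip\noindent
\emph{Step 1: the filters $g_{m+1}$ and $G_{m+1}$.}
By (A) there is an $N_m[L][g_m]$-generic $g\subset\Col(\nu_m,\bar\theta)$ which gives
the same extension as $J_m\times h_m$. Let $g_{m+1}=g_m*g$ and
$$R=N_m[L][g_{m+1}]=S_m[h_m].$$
By (a), $k_m$ lifts through $g_m$ in $V[L][G_m]$.
In this model $k_m[g]$ is a chain in $\Col(\theta_m^+,\theta_{m+1})$ of size
$|\nu_m|<\theta_m^+$. So its union is a condition.
Choose a $V[L][G_m]$-generic $G$ containing it, and let $G_{m+1}=G_m*G$.
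Then $k_m[g_{m+1}]\subset G_{m+1}$.
If $m<n$, this gives (a) for $m+1$ by Proposition~\ref{ground}(4).

\smallskip\noindent
\emph{Step 2: the filter $J_{m+1}$.}
By (B), $e_m[G]$ generates an $S_m$-generic
$H\subset\Col(\lambda,\theta_{m+1})^{S_m}$.
So $e_m$ lifts to $V[L][G_{m+1}]\to S_m[H]$.
As $H$ adds no subsets of $\bar\theta$, the filter $h_m$ is generic over $S_m[H]$.
Thus $H$ is $R$-generic.
By Easton's lemma, its poset adds no sequences of length $<\lambda$ over $R$.

Let $i=i_m$, $r=n-m-1$ and $\eta=\eta_r$. We lift $i$ to $R$ by Laver's argument.
Write $\mathbb L*\bar P_{m+1}\simeq\mathbb L_\eta*\dot Q$, where $Q$ is
$\eta$-directed closed and of size $\le\bar\theta$ in $N_m[L_\eta]$.
Let $L_\eta*I$ be the corresponding form of $L*g_{m+1}$.
By the choice of $D_r(\theta_m)$ we have $i(f_r)(\eta)\ge\bar\theta$.
Hence a copy of $Q$ is offered in the lottery at stage $\eta$ of $i(\mathbb L_\eta)$,
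and the stages in $(\eta,\bar\theta]$ are trivial. So below a suitable condition
$$i(\mathbb L_\eta)\simeq\mathbb L_\eta*\dot Q*\dot Q',$$
where $Q'$ is $\lambda$-closed in $N_{m+1}[L][g_{m+1}]$.
By (C) this model is closed under $\bar\theta$-sequences in $R$.
Moreover $|i(\lambda)|=\lambda$ in $N_m$ by GCH, so $R$ can list its dense subsets of
$Q'$ in length $\lambda$.
We may therefore build a generic $I'\subset Q'$ in $R$, and lift $i$ by setting
$i(L_\eta)=L_\eta*I*I'$.
Now $i[I]$ lies in $N_{m+1}[i(L_\eta)]$, where it is a directed subset of $i(Q)$ of size
$<i(\eta)$.
Below a lower bound of it we build a generic for $i(Q)$ in the same way.
This lifts $i$ to $R$, inside $R$.
Finally, by (B), $i$ lifts to $R[H]$, inside $R[H]$.

Restrict the last embedding to
$S_m[H]=N_m[L_\eta][L^\eta*g_m*J_m*H]$. Its target is
$$S_{m+1}=N_{m+1}[L][g_{m+1}][J_{m+1}],\quad\text{where }
J_{m+1}=I'*i(L^\eta*g_m*J_m*H).$$
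In $N_m[L_\eta]$ the poset for $L^\eta*g_m*J_m*H$ is $\eta$-closed and of size
$\le\theta_{m+1}$.
Also $\lambda<i(\eta)<\theta_{m+1}=i(\theta_{m+1})=\bar\theta_{m+2}$.
So the poset for $J_{m+1}$ is $\lambda$-closed and of size $\le\bar\theta_{m+2}$.
Thus $i\circ e_m$ is a lift of $e_{m+1}$ as in (b).

\smallskip\noindent
\emph{Step 3: the filter $h_{m+1}$.}
We apply Lemma~\ref{diamond} in $R[H]$ to the embedding $i:R[H]\to M$ from Step~2, with
$\nu=\lambda$.
In $R$, and hence in $R[H]$, we have $\lambda=\nu_m^+=2^{\nu_m}$ and
$\nu_m^\eta=\nu_m$. This gives condition (1).
Condition (2) holds because $i$ lifts an ultrapower by a measure on a set of size
$\bar\theta$.
Every sequence of ordinals of length $<\lambda$ in $R[H]$ lies in $R$, and so in
$N_{m+1}[L][g_{m+1}]\subset S_{m+1}\subset M$.
This gives condition (3), and shows that $S_{m+1}$ and $M$ have the same
$\Col(\lambda,i(\lambda))$.
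So $R[H]$ contains an $S_{m+1}$-generic filter on this poset.
Since $|\theta_{m+1}|=\lambda$ in $S_m[H]$, we have $|\bar\theta_{m+2}|=i(\lambda)$ in
$S_{m+1}$.
So the poset is isomorphic in $S_{m+1}$ to $\Col(\nu_{m+1},\bar\theta_{m+2})$, and we
get (c).

\smallskip
After Step~1 for $m=n$, the embedding $k_n$ lifts in $V[L][G_{n+1}]$ to
$$k:(H_{\bar\theta_{n+1}^{++}})^{N_n}[L][g_{n+1}]\to
(H_{\mu^{+n+3}})^{V[L][G_{n+1}]}.$$
Work in $V[L][G_{n+1}]$ and let $x=k[\nu_{n+1}]$.
Then $\mu\subset x$, and for $l\le n+1$ the set $x\cap\mu^{+l+1}=k[\nu_l]$ has size
$\mu^{+l}$.
So $x$ is a witness for every $F:(\mu^{+n+2})^{<\omega}\to\mu^{+n+2}$ in the range of
$k$.
But if some $F$ had no witness, then by elementarity such an $F$ could be found in the
range of $k$.
\end{proof}

\section{The main forcing}
This section treats a Radin forcing \cite{r} with interleaved collapses, in the style
of \cite{fw,cg}.
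The arguments follow the usual pattern (see \cite[\S5]{g}).
We include them because our collapses start right at the successors of the Radin points.

From here on $V$ denotes $V[L]$, and $j^*$ denotes its lift.
Every $\theta\in A\cup\{\kappa\}$ is still inaccessible, with $2^\theta=\theta^+$.

By recursion on $\theta\in A\cup\{\kappa\}$ we define the \emph{measure sequences} on
$\theta$.
These are the objects $u=(\theta,\langle(U_\xi,K_\xi):\xi<\ell\rangle)$ with
$\ell<\theta^{++}$ such that for each $\xi<\ell$:
\begin{itemize}
\item $U_\xi$ is a $\theta$-complete ultrafilter on the set of measure sequences on
smaller cardinals, with ultrapower $j_\xi:V\to M_\xi$,
\item the identity function represents the initial segment $u|\xi$ in $M_\xi$, and
\item $K_\xi\subset\Col(\theta^+,j_\xi(\theta))^{M_\xi}$ is $M_\xi$-generic.
\end{itemize}
We write $\kappa_u=\theta$ and $\ell_u=\ell$. Note that $u\in H_{\theta^{++}}$.

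Let $Q_\theta\subset V_\theta$ consist of the pairs $(v,d)$, where $v$ is a measure
sequence with $\kappa_v<\theta$ and $d\in\Col(\kappa_v^+,\theta)$.
A subset of $Q_\theta$ is \emph{open} if it is closed under extending $d$.
Let $\cG_{u\xi}$ be the filter on $Q_\theta$ generated by the open sets
$$\{(v,d):v\in B,\ d\supset h(v)\}\qquad(B\in U_\xi,\ [h]_{U_\xi}\in K_\xi).$$
Let $\cF_u=\bigcap_{\xi<\ell}\cG_{u\xi}$, which is $\mathcal P(Q_\theta)$ if $\ell=0$.
Each member of $\cF_u$ includes an open member. We need three further properties.
\begin{itemize}
\item[(F1)] $\cG_{u\xi}$ is $\theta$-complete and closed under the diagonal
intersections
$$\triangle_{s\in V_\theta}Y_s=\{(v,d):(v,d)\in Y_s\text{ for all }s\in V_{\kappa_v}\}.$$
This is because $v\mapsto\kappa_v$ represents $\theta$, and any $\theta$ members of
$K_\xi$ have a lower bound in $K_\xi$.
\item[(F2)] If $Y$ is open, then $Y$ or its complement is in $\cG_{u\xi}$.
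This is because some $d\in K_\xi$ is either in the open set
$\{d:(u|\xi,d)\in j_\xi(Y)\}$ or has no extension in it.
\item[(F3)] Each $Y\subset Q_\theta$ is represented in $M_\xi$ by
$v\mapsto Y\cap V_{\kappa_v}$, and $M_\xi$ computes $\cG_{u\zeta}$ correctly for
$\zeta<\xi$.
In particular, $Y\in\cF_{u|\xi}$ iff $Y\cap V_{\kappa_v}\in\cF_v$ for $U_\xi$-almost
all $v$.
\end{itemize}

Let $\rho\in A\cap\kappa_u$. A condition in $R(\rho,u)$ is a sequence
$$p=\langle(c_0,w_0,Y_0),\dots,(c_l,w_l,Y_l)\rangle$$
of the following kind.
The $w_m$ are measure sequences with $\rho<\kappa_{w_0}<\dots<\kappa_{w_l}$ and $w_l=u$.
Each $Y_m\in\cF_{w_m}$ is open.
Finally $c_m\in\Col(\rho_m^+,\kappa_{w_m})$, where $\rho_0=\rho$ and
$\rho_{m+1}=\kappa_{w_m}$.

A sequence $\langle(d_r,v_r,Z_r):r\le t\rangle$ \emph{refines} a triple $(c,w,Y)$ if
$v_t=w$, $d_0\supset c$, $Z_r\subset Y$ for $r\le t$, and $(v_r,d_{r+1})\in Y$ for
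$r<t$.
For conditions $p$ and $q$, let $q\le p$ if $q$ results from replacing each triple of
$p$ by a refinement.
The extension is \emph{direct} if the length stays the same.
Direct extension is a $\rho^+$-closed order.
Below $p$, for each $m<l$, the poset is the product of a cone in $R(\rho,w_m)$ and a
cone in $R(\kappa_{w_m},u)$.

The \emph{stem} of $p$ is
$s=\langle c_0,w_0,Y_0,\dots,w_{l-1},Y_{l-1},c_l\rangle\in V_{\kappa_u}$, and we write
$p=(s,Y_l)$.
Conditions with the same stem are compatible.
So $R(\rho,u)$ is a union of $\kappa_u$ linked sets, and its conditions are coded by
subsets of $\kappa_u$.

\begin{lem}\label{prikry}
Every $p\in R(\rho,u)$ has a direct extension deciding a given statement $\varphi$.
Hence it has a direct extension deciding a given name for a subset of $\rho$.
\end{lem}

\begin{proof}
First let $p$ be a single triple $(c,u,Y)$.
Call a stem $s$ positive if $(s,Y_s)\Vdash\varphi$ for some $Y_s$, and negative if
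$(s,Y_s)\Vdash\neg\varphi$ for some $Y_s$.
Fix such sets, let $Y_s=Y$ for all other $s$, and put $Y^0=Y\cap\triangle_sY_s$.
Any extension of $(s,Y^0)$ is compatible with $(s,Y_s)$.
To see this, discard the pairs $(v,d)$ with $s\notin V_{\kappa_v}$ from the sets in the
refinement of the last triple.
So $(s,Y^0)$ forces $\varphi$ for positive $s$, and $\neg\varphi$ for negative $s$.

Let $Y_s^+$ be the open set of those $(v,d)$ for which some
$s^\frown\langle v,Z,d\rangle$ is a positive stem.
Define $Y_s^-$ likewise.

\begin{claim}
If $Y_s^+\in\cG_{u\xi}$ for some $\xi$, then $s$ is positive.
The same holds for $Y_s^-$ and negative stems.
\end{claim}

Choose $B\in U_\xi$, $[h]\in K_\xi$ and sets $Z_v\subset Y^0$ such that for $v\in B$ we
have $(v,h(v))\in Y^0$ and
$$p_v=(s^\frown\langle v,Z_v,h(v)\rangle,Y^0)\Vdash\varphi.$$
The function $v\mapsto Z_v$ represents an open $Z\subset Y^0$ in $\cF_{u|\xi}$.
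Shrinking $B$, we may assume $Z_v=Z\cap V_{\kappa_v}$ for $v\in B$. Put
\begin{align*}
Y_<&=\{(v,d)\in Z:Z\cap V_{\kappa_v}\in\cF_v\},\\
Y_=&=\{(v,d):v\in B,\ d\supset h(v)\},\\
Y_>&=\{(v,d)\in Y^0:Y_=\cap V_{\kappa_v}\in\cG_{v\zeta}\text{ for some }\zeta<\ell_v\}.
\end{align*}
By (F3) these sets lie in $\cG_{u\zeta}$ for $\zeta<\xi$, $\zeta=\xi$ and $\zeta>\xi$
respectively.
So their union $Y'\subset Y^0$ is an open member of $\cF_u$.
We show that every $q\le(s,Y')$ is compatible with some $p_v$.

Let $\langle(d_r,v_r,X_r):r\le t\rangle$ be the part of $q$ that refines the last
triple.
Take the least $r$ such that $r=t$ or $(v_r,d_{r+1})\notin Y_<$.
Suppose $r<t$ and $(v_r,d_{r+1})\in Y_=$.
Then intersecting $X_0,\dots,X_r$ with $Z$ gives a common extension of $q$ and
$p_{v_r}$.
Otherwise $Y_=\cap V_{\kappa_{v_r}}\in\cG_{v_r\zeta}$ for some $\zeta$.
Then there are $(v,d)\in Y_=\cap X_r$ with $X_r\cap V_{\kappa_v}\in\cF_v$ and with
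$\kappa_v$ arbitrarily large below $\kappa_{v_r}$.
For large enough $\kappa_v$ we can extend $q$ by replacing $(d_r,v_r,X_r)$ with
$(d_r,v,X_r\cap V_{\kappa_v}),(d,v_r,X_r)$.
This brings us to the first case, and the Claim follows.

If a stem $s$ is neither positive nor negative, then the complement of
$Y_s^+\cup Y_s^-$ is in $\cF_u$, by the Claim and (F2).
Let $Y^1\subset Y^0$ be an open member of $\cF_u$ inside the diagonal intersection of
these complements.
Take an extension $\langle(d_r,v_r,X_r):r\le t\rangle$ of $(c,u,Y^1)$ deciding
$\varphi$, and let $s_r=\langle d_0,v_0,X_0,\dots,d_r\rangle$.
Then $s_t$ is positive or negative.
If $s_{r+1}$ is positive or negative, then so is $s_r$, because
$s_r\in V_{\kappa_{v_r}}$ and $(v_r,d_{r+1})\in Y^1\cap(Y_{s_r}^+\cup Y_{s_r}^-)$.
Therefore the direct extension $(s_0,Y^0)$ of $p$ decides $\varphi$.

For longer conditions we use induction on the length.
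Let $p=p_0{}^\frown p_1$, where $p_0\in R(\rho,w)$ and $p_1\in R(\kappa_w,u)$ is a
single triple.
After forcing below $p_1$, there is a maximal antichain $E^+\cup E^-$ below $p_0$ such
that members of $E^+$ force $\varphi$ and members of $E^-$ force $\neg\varphi$.
It has size $\le\kappa_w$, so $(E^+,E^-)$ is coded by a subset of $\kappa_w$.
By the case of single triples and closure, a direct extension of $p_1$ decides
$(E^+,E^-)$.
By induction, a direct extension of $p_0$ decides whether the generic filter meets
$E^+$. Together they decide $\varphi$.
\end{proof}

\begin{lem}\label{regular}
There is a measure sequence $u$ on $\kappa$ with $\ell_u>0$ such that $R(\rho,u)$
preserves the regularity of $\kappa$ for each $\rho\in A$.
\end{lem}

\begin{proof}
We define $(U_\xi,K_\xi)$ for $\xi<\kappa^{++}$.
Suppose the earlier pairs form a measure sequence $u_\xi$ on $\kappa$.
The target of $j^*$ includes $H_{\kappa^{++}}$, and $\kappa\in j^*(A)$.
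So $u_\xi$ is a measure sequence there as well.
Let $U_\xi=\{X:u_\xi\in j^*(X)\}$.
The factor map from $M_\xi$ to the target of $j^*$ is the identity on $\kappa^++1$, and
hence on $(H_{\kappa^{++}})^{M_\xi}$.
So the identity function represents $u_\xi$.
The poset $\Col(\kappa^+,j_\xi(\kappa))^{M_\xi}$ is $\kappa^+$-closed in $V$, and has
$|j_\xi(\kappa^+)|=\kappa^+$ dense subsets in $M_\xi$. So $K_\xi$ can be chosen.

The filters $\cF_{u_\xi}$ decrease with $\xi$, and $2^\kappa=\kappa^+$.
So there is $\ell>0$ such that $u=u_\ell$ satisfies $\cF_u=\cF_{u_{\ell+1}}$.
Let $j=j_\ell$.
Suppose $p$ forces that $\dot f:\gamma\to\kappa$ is cofinal, where $\gamma<\kappa$.
For each $\beta<\gamma$ choose a maximal antichain $E_\beta$ below $p$ deciding
$\dot f(\beta)$.
Then $E=\{p\}\cup\bigcup_\beta E_\beta$ has size $\le\kappa$.
So $Y^*=\bigcap\{j(Y):(s,Y)\in E\}$ is in $j(\cF_u)$.
By the choice of $\ell$ there is $d\in K_\ell$ with $(u,d)\in Y^*$.
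For $q\in E$, the condition $q^*=q^\frown\langle(d,j(u),Y^*)\rangle$ extends $j(q)$.
In $M_\ell$ the set $\{q^*:q\in E_\beta\}$ is predense below $p^*$.
Thus $p^*\le j(p)$ forces $\mathrm{ran}\,j(\dot f)\subset\kappa<j(\kappa)$, a
contradiction.
\end{proof}

\section{Proof of Theorem~\ref{main}}
The collapses added by $R(\rho,u)$ form a product, while Proposition~\ref{local} is
about iterations. This is why we pass to an inner model.

\begin{proof}[Proof of Theorem~\ref{main}]
Let $\rho=\min A$, let $u$ be as in Lemma~\ref{regular}, and let
$\Gamma\subset\Col(\omega,\rho)\times R(\rho,u)$ be $V$-generic.
Let $C\subset A$ consist of $\rho$ and all $\kappa_w<\kappa$ such that $w$ is the middle
entry of a triple of a condition in $\Gamma$.
By density, $C$ is club in $\kappa$, and $\kappa_w$ is a limit point of $C$ iff
$\ell_w>0$.
For $\theta\in C$ let $\theta'$ be the next point of $C$.
Then $\Gamma$ gives a surjection $b_\theta:\theta^+\to\theta'$ which is generic for
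$\Col(\theta^+,\theta')^V$.
Successors of points of $C$ are always computed in $V$.

For $\theta\in C$ we can write $V[\Gamma]=V[\Gamma_\theta\times\Gamma^\theta]$, where
$\Gamma^\theta$ is generic for $R(\theta,u)$.
The poset $B_\theta$ for $\Gamma_\theta$ is $\Col(\omega,\rho)$ if $\theta=\rho$, and
otherwise has the form $\Col(\omega,\rho)\times R(\rho,w)$ with $\kappa_w=\theta$.
It has size $\le\theta^+$ and is a union of $\theta$ linked sets.
A nice $B_\theta$-name in $V[\Gamma^\theta]$ for a subset of $\theta$ is coded by a
subset of $\theta$, and so lies in $V$ by Lemma~\ref{prikry}.
Hence in $V[\Gamma]$, $\theta^+$ is a cardinal and $|\mathcal P(\theta)|=\theta^+$.

For $\theta_0<\dots<\theta_{m+1}$ in $A$, fix in $V$ a list
$\langle\tau_\xi:\xi<\theta_{m+1}\rangle$ of the $P(\theta_0,\dots,\theta_m)$-names for
ordinals $<\theta_{m+1}$, up to equivalence. Then
$(p,c)\mapsto(p,\langle\tau_{c(\zeta)}:\zeta\in\mathrm{dom}\,c\rangle)$ is a projection
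$$P(\theta_0,\dots,\theta_m)\times\Col(\theta_m^+,\theta_{m+1})\to
P(\theta_0,\dots,\theta_{m+1}).$$
Indeed, given $(p',\dot d)$ below the image of $(p,c)$, strengthen $p'$ to decide the
length of $\dot d$, and extend $c$ by indices of names for the new entries.

A \emph{block} is a sequence $\langle\theta_m:m<\omega\rangle$ such that $\theta_0$ is
$\rho$ or a limit point of $C$ below $\kappa$, and $\theta_{m+1}=\theta_m'$.
The blocks partition $C$.
Along a block, the projections turn $b_{\theta_0},\dots,b_{\theta_m}$ into a
$V$-generic $G_{m+1}\subset P(\theta_0,\dots,\theta_{m+1})$.
Let $b^*_{\theta_m}:\theta_m^+\to\theta_{m+1}$ be the surjection added by its last
iterand.
Let $W\subset V[\Gamma]$ be the extension of $V$ by a set of ordinals canonically coding
$\Gamma_\rho$, $C$ and $\langle b_\theta^*:\theta\in C\rangle$.
As an intermediate model of ZFC, $W$ is a generic extension of the original ground
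model.

In both $W$ and $V[\Gamma]$, the infinite cardinals below $\kappa$ are $\omega$, the
limit points of $C$, and the $\theta^+$ for $\theta\in C$.
So GCH holds below $\kappa$ in $W$, and $\kappa$ is inaccessible there by
Lemma~\ref{regular}.
Moreover each infinite cardinal below $\kappa$ is $|\theta_0|$ or one of its finite
successors, for some block.
By Lemma~\ref{basic}(1), it is enough to fix a block and $n<\omega$, and to prove
$\CC(|\theta_0|,n)$ in $W$.

Let $\theta=\theta_{n+1}$, and let $F:(\theta_n^+)^{<\omega}\to\theta_n^+$ be in $W$.
The filters $\Gamma_{\theta_0}$, $G_{n+1}$ and $\Gamma^\theta$ are mutually generic.
The objects generating $W$ can be computed from them, so
$$V[G_{n+1}]\subset W\subset V[\Gamma^\theta][\Gamma_{\theta_0}\times G_{n+1}].$$
The poset $B_{\theta_0}\times P(\theta_0,\dots,\theta_{n+1})$ has size $\theta$.
So $F$ has a name in $V[\Gamma^\theta]$ coded by a subset of $\theta$, and this name is
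in $V$ by Lemma~\ref{prikry}.
Thus $F\in V[G_{n+1}][\Gamma_{\theta_0}]$.

In $V[G_{n+1}]$ we have $\CC(\theta_0,n)$, by Proposition~\ref{local} and
Lemma~\ref{basic}(1).
There $B_{\theta_0}$ is $\theta_0^+$-cc, being a union of $\theta_0$ linked sets.
By Lemma~\ref{basic}(2), $F$ has a witness $x\in V[G_{n+1}]\subset W$.
In $W$ it satisfies $\theta_0\subset x$, $|x\cap\theta_0^+|=|\theta_0|$, and
$|x\cap\theta_{l+1}^+|=\theta_l^+$ for $l<n$.
Since $\theta_l^+=|\theta_0|^{+l+1}$ in $W$, this proves $\CC(|\theta_0|,n)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{all}]
Consider a structure on $\mu^{+a_0}$ with functions giving, for each $s<a_0$, injections
of the ordinals $<\mu^{+s+1}$ into $\mu^{+s}$.
If $x$ is a substructure and $x\cap\mu^{+s}$ is infinite, then
$|x\cap\mu^{+s+1}|\le|x\cap\mu^{+s}|^+$.
So CC implies $b_k-b_{k+1}\le a_k-a_{k+1}$ for $k<n$, and clearly $b_n\le a_n$.

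Conversely, let $t=a_0$.
Call $\phi:t+1\to\omega$ a pattern if $\phi(0)=0$ and $\phi(s+1)-\phi(s)\in\{0,1\}$ for
$s<t$.
If the inequalities hold, then some pattern maps each $a_k$ to $b_k$.
We show by induction on $t-\phi(t)$ that for each pattern $\phi$ and countably many
finitary functions on $\mu^{+t}$, there is a closed set $x$ with
$|x\cap\mu^{+s}|=\mu^{+\phi(s)}$ for all $s\le t$.

If $\phi(t)=t$, take $x=\mu^{+t}$.
Otherwise let $l$ be least with $\phi(l+1)=l$.
Let $\psi(s)=s$ for $s\le l$, and $\psi(s)=\phi(s)+1$ for $s>l$.
Take $x'$ for the pattern $\psi$, and bijections
$\sigma_s:\mu^{+\psi(s)}\to x'\cap\mu^{+s}$.
Transfer the given functions to $\mu^{+\psi(t)}$ by $\sigma_t$, and add the maps
$\sigma_t^{-1}\circ\sigma_s$ and their inverses.
The proof of Theorem~\ref{main} gives $\CC(\mu^{+l},\phi(t)-l)$, so these functions
have a common witness $y$.
Then $x=\sigma_t[y]$ is closed under the given functions, and
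$x\cap\mu^{+s}=\sigma_s[y\cap\mu^{+\psi(s)}]$ has size $\mu^{+\phi(s)}$.
\end{proof}

\begin{rem}
A natural strengthening of Theorem~\ref{main} would give, for every infinite $\mu$, the
infinite version
$(\dots,\mu^{+3},\mu^{+2},\mu^+)\twoheadrightarrow(\dots,\mu^{+2},\mu^+,\mu)$.
We do not prove this, and we do not know whether it holds in $W$.
The construction of \S4 is finite because each ultrapower $i_m$ has its critical point
below those of the earlier ones.
\end{rem}

\end{document}
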